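\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}
\nc{\LS}{\on{LS}}
\nc{\Dmod}{\on{D-mod}}
\nc{\IndCoh}{\on{IndCoh}}
\nc{\QCoh}{\on{QCoh}}
\nc{\Nilp}{{\on{Nilp}}}
\nc{\Sing}{\on{Sing}}
\nc{\Hom}{\on{Hom}}
\nc{\Funct}{\on{Funct}}
\nc{\Vect}{\on{Vect}}
\nc{\Sym}{\on{Sym}}
\nc{\Sph}{\on{Sph}}
\nc{\Spec}{\on{Spec}}
\nc{\Eis}{\on{Eis}}
\nc{\CT}{\on{CT}}
\nc{\Eiss}{\on{Eis}^{\on{spec}}}
\nc{\CTs}{\on{CT}^{\on{spec}}}
\nc{\pt}{\on{pt}}
\nc{\colim}{\operatornamewithlimits{colim}}
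\nc{\BL}{\mathbb L}
\nc{\bA}{\mathbf A}
\nc{\bC}{\mathbf C}
\nc{\bD}{\mathbf D}
\nc{\bH}{\mathbf H}
\nc{\bN}{\mathbf N}
\nc{\cbA}{\check{\mathbf A}}
\nc{\cbC}{\check{\mathbf C}}
\nc{\cbH}{\check{\mathbf H}}
\nc{\cG}{{\check G}}
\nc{\cB}{{\check B}}
\nc{\cP}{{\check P}}
\nc{\cQ}{{\check Q}}
\nc{\cM}{{\check M}}
\nc{\cg}{\check{\mathfrak g}}
\nc{\cp}{\check{\mathfrak p}}
\nc{\cn}{\check{\mathfrak n}}
\nc{\fn}{\mathfrak n}
\nc{\fL}{\mathfrak L}
\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}
\nc{\CM}{\mathcal M}
\nc{\CN}{\mathcal N}
\nc{\CO}{\mathcal O}
\nc{\CX}{\mathcal X}
\nc{\sfp}{\mathsf p}
\nc{\sfq}{\mathsf q}
\nc{\LSP}{\LS^{\log}_{\cP}}
\nc{\wh}{\widehat}

\begin{document}

\title[Parabolic induction with Iwahori ramification]{Parabolic induction and the geometric Langlands equivalence with Iwahori ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Langlands equivalence between Eisenstein-generated categories to parahoric level structure at finitely many points, for every reductive group and every curve. The extension covers all local systems with unipotent monodromy whose semisimplification is unramified, and in particular the whole principal series.
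\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\ssec{What is proved in this paper?}

\sssec{}
Let $X$ be a smooth projective connected curve over an algebraically closed field $k$ of characteristic $0$, and let $G$ be a connected reductive group. The main theorem of \cite{GLC3} (Theorem 17.1.2) says that the Langlands functor $\BL_G$ restricts to an equivalence
\begin{equation}\label{e:old}
\Dmod(\Bun_G)_{\Eis}\simeq \IndCoh_\Nilp(\LS_\cG)_{\on{red}},
\end{equation}
granted the geometric Langlands conjecture for proper Levi subgroups. That conjecture has since been proved \cite{GLC5}. Here we go past the unramified case.

\sssec{}
Fix a non-empty finite set $S\subset X$ and a \emph{level}, by which we mean a collection $Q=(Q_x)_{x\in S}$ of standard parabolics. Let $\Bun^Q$ classify $G$-bundles with a $Q_x$-reduction at each $x\in S$. Let $\LS^Q$ classify $\cG$-bundles with a $\cQ_x$-reduction at each $x\in S$ and a logarithmic connection whose residue at $x$ lies in the nilradical $\cn_{Q_x}$. The tamely ramified Langlands conjecture, in its unipotent form, predicts that
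\begin{equation}\label{e:conj}
\Dmod(\Bun^Q)\simeq\IndCoh_\Nilp(\LS^Q).
\end{equation}

\sssec{}
Let $\Pi$ be a set of standard parabolics of $G$, possibly containing $G$. We always assume that $\Pi$ is \emph{saturated}: if $P\in\Pi$ and the Levi of $P'$ is Weyl-conjugate to a subgroup of the Levi of $P$, then $P'\in\Pi$.

Let $\Dmod(\Bun^Q)_\Pi$ be the subcategory generated by the Eisenstein series of objects of $\Dmod(\Bun_M)$, where $M$ runs over the Levi quotients of the $P\in\Pi$, and by their images under all Hecke functors at $S$. Let $\LS^Q_\Pi\subset\LS^Q$ be the locus of connections that have a horizontal $\cP$-reduction, with $P\in \Pi$, whose induced $\cM$-connection has no poles. This locus is closed.

\begin{thm}\label{t:intro}
For all $X,S,G,Q$ and $\Pi$, the unramified Langlands functor gives rise to an equivalence between $\Dmod(\Bun^Q)_\Pi$ and the subcategory of $\IndCoh_\Nilp(\LS^Q)$ of objects set-theoretically supported on $\LS^Q_\Pi$. It is compatible with Eisenstein series, with constant terms, and with Hecke functors both at $S$ and away from $S$.
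\end{thm}

The compatibilities are spelled out in Theorem \ref{t:main}.

\sssec{}
The following special cases show the range of the theorem.
\begin{itemize}
\item If every $Q_x$ equals $G$ and $\Pi$ consists of the proper parabolics, we get back \eqref{e:old}.
\item If $\Pi=\{B\}$, then $\LS^Q_\Pi$ consists of all local systems that reduce to $\cB$. So \eqref{e:conj} holds on the \emph{entire principal series}, in every genus.
\item For $G$ of semisimple rank one, this is the whole Eisenstein part.
\item If $\Pi$ contains all parabolics, then $\LS^Q_\Pi$ consists of all local systems with unramified semisimplification.
\end{itemize}
We also deduce \eqref{e:conj} in full for $GL_2$ on an elliptic curve with one marked point (Corollary \ref{c:elliptic}).

\sssec{}
We do not prove \eqref{e:conj} in general. Local systems with ramified semisimplification are not covered. In semisimple rank at least two, some of these are reducible; they are induced from a Levi subgroup for which \eqref{e:conj} is itself open. Our method cannot reach them, because it reads everything off the formal neighborhood of the unramified locus.

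\ssec{The logical structure}

\sssec{}
Each side of \eqref{e:conj} has a \emph{spherical part}, generated from the unramified category by Hecke functors at $S$. On the spectral side it consists of the objects supported where all residues vanish. The enhanced results of \cite{GLC3} identify the two spherical parts, compatibly with constant terms.

In general, Eisenstein series do not lie in the spherical part: an extension of unramified local systems can have non-zero residues.

\sssec{}
Our main observation is that a compact Eisenstein series is nevertheless \emph{complete}, i.e., determined by its maps to spherical objects. On the spectral side the reason is that the center of $\cM$ contracts the residues to $0$. On the geometric side, multiplying by the $n$-th power of the ideal of the unramified locus pushes an Eisenstein series out of any given quasi-compact open substack once $n$ is large. So the equivalence of spherical parts extends to Eisenstein series.

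\sssec{}
Two more steps are needed. A local form of the same principle recovers the affine Hecke category from its action on the affine Grassmannian; this lets us match Hecke translates on the two sides. A computation with singular support then identifies the category that the spectral Eisenstein series generate.

\ssec{Relation to earlier work}

\sssec{}
Besides \cite{GLC1,GLC2,GLC3,GLC5}, we rely on Bezrukavnikov's equivalence \cite{Bez}, in the $\infty$-categorical form of Chen and Dhillon \cite{CD}. The unramified theorem has been carried to positive characteristic in \cite{GR,OAI1}.

In the ramified case, Nadler and Yun \cite{NY} treat the Betti conjecture in rank one for $\mathbb P^1$ with three points. F{\ae}rgeman \cite{Fae} studies the spectral action and eigensheaves for irreducible parameters; see \cite{OAI2} for tame eigensheaves in positive characteristic. The closest work is that of Nam \cite{Nam}, who announces a Langlands functor at Iwahori level and proves the local equivalences needed to study it. He does not claim a global equivalence. We neither use his functor nor compare it with ours.

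\sssec{}
Several ideas are borrowed. The contraction by the center of $\cM$ appears in \cite[Sect.~17.4]{GLC3}, and a related full faithfulness statement on $\LS_\cG$ is due to Beraldo \cite{Ber}. Lemma \ref{l:GAGA} is a form of coherent completeness, cf.\ \cite{AHR}. Recovering a Hecke category from endomorphisms of a module is proposed in \cite{CD}. The passage from an unramified statement to the spherical part of its Iwahori version is used in \cite{LPY}. Section \ref{s:gen} adapts \cite[Theorem 13.3.6]{AG}.

\ssec{Conventions and notation}

\sssec{}
We use the language of DG categories as in \cite{GLC3}, whose numbering we quote from the September 2024 version. Stacks and fiber products are derived, $\Hom$ is the mapping complex, and the superscript $c$ denotes compact objects. ``Generated'' means generated under colimits and shifts.

D-modules are half-twisted as in \cite{GLC3}. Since $S$ is fixed, the twist can be trivialized, and we suppress it. Our standard parabolics are the ones denoted $P^-$ in \cite{GLC3}. We write $G_S:=G^S$, and regard a standard parabolic $P\subset G$ also as the constant level $(P)_{x\in S}$.

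\section{The ramified categories}

This section sets up the local and global categories and the functors between them.

\ssec{Hecke categories}

\sssec{}
For a level $Q$, let $J_Q\subset\fL(G_S)$ be the corresponding parahoric subgroup. Let $\bH_{Q,Q'}$ be the ind-completion of the category of bounded constructible complexes with finite-dimensional support on $J_Q\backslash\fL(G_S)/J_{Q'}$. Put
$$\bH:=\bigoplus_{Q,Q'}\bH_{Q,Q'},\qquad \bC_Q:=\Dmod(\Bun^Q),\qquad \bC:=\bigoplus_Q\bC_Q.$$
Convolution, denoted $\circ$, makes $\bH$ monoidal. It acts on $\bC$, and we denote the action by $*$. The corner $\bA:=\bH_{G,G}$ is the renormalized spherical category at $S$.

\sssec{}
On the spectral side put
$$\CN_Q:=\cn_Q/\cQ,\qquad Z_{Q,Q'}:=\CN_Q\underset{\cg_S/\cG_S}\times\CN_{Q'},\qquad \cbH_{Q,Q'}:=\IndCoh(Z_{Q,Q'}),$$
and define $\cbH$ and $\cbA$ as above. Direct image along the diagonal gives a monoidal functor $\QCoh(\CN_Q)\to\cbH_{Q,Q}$, $\CF\mapsto\Delta_*(\CF\otimes\omega)$, which we omit from the notation.

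Both $\bH$ and $\cbH$ are rigid: they are compactly generated, the unit is compact, and every compact $h$ has left and right duals $h^L,h^R$. For $\bH$ this comes from the ind-properness of affine flag varieties; for $\cbH$ see \cite{BNP}.

\sssec{}\label{sss:theta}
For each level $Q$ choose a cocharacter $\theta$ of the center of the Levi of $\cQ$ that has strictly positive weights on $\cn_Q^*$. For a constant level $P$, take the cocharacter of $Z(\cM)$ given by the character $\det(\fn_P^*)$ of $M$. From now on ``weight'' means weight of $\theta$. Since $Z(\cM)$ acts on every $\cM$-local system, each object of $\IndCoh(\LS_\cM)$ is graded by weight.

\ssec{Local systems with nilpotent residues}

\sssec{}
Let $Y$ be the stack of $\cG$-bundles with a logarithmic connection with poles in $S$. The residues give a map $Y\to\cg_S/\cG_S$. For $Z\to\cg_S/\cG_S$ write $Y_Z$ for the base change. Then $\LS^Q=Y_{\CN_Q}$, and $\LS^G=\LS_\cG$.

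Let $\LSP$ be the stack of logarithmic $\cP$-connections with residues in $\cn_P$. It has maps
$$\LS^P\overset{\sfp}\longleftarrow\LSP\overset{\sfq}\longrightarrow\LS_\cM.$$
The map $\sfq$ is quasi-smooth, with relative tangent complex $R\Gamma(X,\cn_{P,\sigma}\to\cn_{P,\sigma}\otimes\omega_X(S))[1]$ at $\sigma$.

\begin{lem}\label{l:geom}
\emph{(a)} The stack $\LS^Q$ is quasi-compact, and $\sfp$ is schematic and proper.

\emph{(b)} For $x\in S$, the map $\LSP\to\LS_\cM\times_{\pt/\cM}\pt/\cP$, given by $\sfq$ and the fiber at $x$, is affine.
\end{lem}

\begin{proof}
(a) In a logarithmic connection with nilpotent residues, every horizontal subbundle has degree $0$. A step of the Harder--Narasimhan filtration with slope gap greater than $2g-2+|S|$ would be horizontal of positive degree. So the bundles that occur form a bounded family.

In Pl\"ucker terms, a horizontal $\cP$-reduction is a system of horizontal line subbundles, all of degree $0$. In Drinfeld's compactification, which is proper over the stack of bundles, horizontality is a closed condition. A horizontal subsheaf of degree $0$ is saturated, because its saturation also has degree $0$. So the horizontal locus misses the boundary. The remaining conditions at $S$ are closed.

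(b) Filter the unipotent radical of $\cP$ by normal subgroups whose successive quotients $V$ are representations of $\cM$. Our map becomes a tower. Each step is a base change of the zero section of the stack attached to
$$R\Gamma(X,V_\sigma(-x)\to V_\sigma\otimes\omega_X(S))[2].$$
A horizontal section that vanishes at $x$ is zero, so this complex has Tor-amplitude $[-1,0]$. The stack is thus locally a quotient of one vector bundle by another, and its zero section is affine.
\end{proof}

\sssec{}\label{sss:AG}
Let $f:Z_1\to Z_2$ be a map of quasi-compact quasi-smooth stacks with affine diagonal. Write $\Sing(f):\Sing(Z_2)\times_{Z_2}Z_1\to\Sing(Z_1)$ for its codifferential, and let $\Lambda_i\subset\Sing(Z_i)$ be closed and conical. We use the following facts \cite[Theorem 7.1.3, Corollary 7.6.2, Theorem 7.8.2, Sect.~8.4]{AG}.
\begin{enumerate}
\item[(S1)] If $\Sing(f)$ maps $\Lambda_2$ into $\Lambda_1$, then $f^!$ maps $\IndCoh_{\Lambda_2}$ to $\IndCoh_{\Lambda_1}$; so does $f^*$ when $f$ is quasi-smooth. If $f$ is schematic and $\Sing(f)^{-1}(\Lambda_1)$ projects into $\Lambda_2$, then $f_*$ maps $\IndCoh_{\Lambda_1}$ to $\IndCoh_{\Lambda_2}$.
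\item[(S2)] If $f$ is affine and quasi-smooth and $\Lambda_1$ is the image of $\Lambda_2$, then $f^*(\IndCoh_{\Lambda_2})$ generates $\IndCoh_{\Lambda_1}$.
\item[(S3)] If $f$ is schematic and proper and $\Lambda_2$ is the projection of $\Sing(f)^{-1}(\Lambda_1)$, then $f_*(\IndCoh_{\Lambda_1})$ generates $\IndCoh_{\Lambda_2}$.
\end{enumerate}

\sssec{}\label{sss:sing}
The relative tangent complex of $Y\to\cg_S/\cG_S$ is $R\Gamma(X,\cg_\sigma(-S)\to\cg_\sigma\otimes\omega_X)[1]$. So $Y_Z$ is quasi-smooth when $Z$ is. By Serre duality and an invariant form on $\cg$, the $H^{-1}$ of the relative cotangent complex is the space $\Gamma_\nabla(\cg_\sigma)$ of horizontal sections.

Thus a point of $\Sing(Y_Z)$ has a component $a\in\Gamma_\nabla(\cg_\sigma)$, which determines it when $Z$ is smooth. Define $\Nilp\subset\Sing(Y_Z)$ by requiring $a$ to be nilpotent, and put
$$\cbC_Q:=\IndCoh_\Nilp(\LS^Q),\qquad\cbC:=\bigoplus_Q\cbC_Q.$$

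In the same way, the map $\LSP\to\CN_P$ identifies $\Sing(\LSP)$ with a subspace of $\Gamma_\nabla(\cg_\sigma/\cn_{P,\sigma})$. In these terms $\Sing(\sfp)$ is reduction modulo $\cn_P$, and $\Sing(\sfq)$ comes from the inclusion $\cp/\cn_P\subset\cg/\cn_P$.

\sssec{}
The category $\cbH$ acts on $\bigoplus_Q\IndCoh(\LS^Q)$ by $h*F=\on{pr}_*\Delta^!(h\boxtimes F)$. Here $\Delta$ and $\on{pr}$ are the base changes to $Y$ of
$$Z_{Q,Q'}\times\CN_{Q'}\longleftarrow Z_{Q,Q'}\longrightarrow\CN_Q.$$
Their codifferentials preserve the component $a$. By (S1), $\cbC$ is therefore a submodule.

If $a$ lies in $\cp$ and is nilpotent modulo $\cn_P$, then $a$ is nilpotent. So (S1) also shows that we have a functor
$$\Eiss_P:=\sfp_*\circ\sfq^*:\IndCoh_\Nilp(\LS_\cM)\to\cbC_P.$$
It preserves coherence. We denote its right adjoint by $\CTs_P$.

\ssec{The geometric constant term}

\sssec{}
Consider $\Bun^P\overset{\sfp}\leftarrow\Bun_P\overset{\sfq}\to\Bun_M$, and put $\CT_P:=\sfq_*\circ\sfp^!$. We build into $\sfq$ the translation by $\rho_P(\omega_X)$, and into $\CT_P$ the cohomological shift, that occur in \cite[Theorem 15.6.5]{GLC3}. The functor $\CT_P$ is continuous. Its left adjoint $\Eis_P$ will be shown to exist in Proposition \ref{p:geom}.

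\sssec{}
For a category $\bD$ acted on by $\fL(G_S)$, the natural functor
\begin{equation}\label{e:Jacquet}
\bD^{J_P}\to\bD^{\fL^+(M_S)}_{\fL(N_{P,S})}
\end{equation}
is an equivalence. See \cite[Theorem 6.2.1]{Ra} for $P=B$, and the proof of \cite[Lemma 3.7.4]{GLC3} for the parabolic version.\footnote{For a suitable central cocharacter $z$ of $M$, the target is the colimit of the invariants for the groups $t^{-iz}J_Pt^{iz}$. Each transition functor is convolution with a costandard object. Pullback to Iwahori level intertwines it with the corresponding Iwahori costandard object, so it is invertible.} A representation $V$ of $\cM_S$ acts on the target of \eqref{e:Jacquet}, and on $\Dmod(\Bun_M)$, through $\Sph_M$. We denote these actions by $V\star-$, with the cohomological shift of \cite[Sects.~1.3, 1.5]{GLC3}.

\begin{lem}\label{l:J}
For finite-dimensional $V$ there is an object $\mathsf J_V\in\bH^c_{P,P}$ such that \eqref{e:Jacquet} takes $\mathsf J_V*-$ to $V\star-$ for all $\bD$. Moreover,
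$$\CT_P(\mathsf J_V*F)\simeq V\star\CT_P(F),\qquad F\in\bC_P.$$
\end{lem}

\begin{proof}
Take $\bD=\Dmod(\fL(G_S)/J_P)$ and let $\mathsf J_V$ be the result of applying $V\star-$ to the unit. Convolution with $F\in\bD^{J_P}$ is an $\fL(G_S)$-equivariant functor to $\bD$, so $\mathsf J_V*F\simeq V\star F$ in general.

The functor $V\star-$ has the continuous right adjoint $V^*\star-$, so it preserves compactness. Let $K$ be the pro-unipotent radical of $J_P$. The pullback of the unit to $J_P\backslash\fL(G_S)/K$ is compact, hence so is the pullback of $\mathsf J_V$. Thus $\mathsf J_V$ is constructible, with finite-dimensional support.

Finally, $\CT_P$ comes from pull-push between the stacks with full level structure at $S$. That functor is $\fL(P_S)$-equivariant, and $\fL(N_{P,S})$ acts trivially on its target; cf.\ \cite[Sects.~8.3, 8.4]{GLC3}. So $\CT_P$ is the composition of \eqref{e:Jacquet} with a $\Sph_M$-linear functor.
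\end{proof}

\section{Spherical parts and the local equivalence}

In this section we restate the results of \cite{GLC3} as an equivalence of spherical parts, and show that it is linear over the whole Hecke category.

\ssec{The spherical part of a module}

\sssec{}
This subsection applies to $\bH$ and to $\cbH$ alike. Let $\bD=\bigoplus\bD_Q$ be an $\bH$-module with $\bD_G$ compactly generated. Its \emph{spherical part} $\bD^0$ is the submodule generated by the objects $n*c$, for $n\in\bH^c_{Q,G}$ and $c\in\bD^c_G$.

Put $\bN:=\bigoplus_Q\bH_{G,Q}$, an $(\bA,\bH)$-bimodule, and consider the $\bH$-linear functor
$$\rho:\bD\to\Funct_\bA(\bN,\bD_G),\qquad \rho(F)(m)=m*F.$$

\begin{lem}\label{l:Morita}
The restriction of $\rho$ to $\bD^0$ is an equivalence. It identifies $\rho$ with the right adjoint $\Gamma:\bD\to\bD^0$ of the inclusion.
\end{lem}

\begin{proof}
For $m\in\bN^c$, the functor $-\circ m:\bA\to\bN$ has the $\bA$-linear right adjoint $-\circ m^L$. Hence evaluation at $m$ has the left adjoint $c\mapsto\rho(m^L*c)$. The evaluation functors are continuous and jointly conservative, so the objects $\rho(m^L*c)$, with $c$ compact, are compact generators of the target. For every $F$,
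$$\Hom(\rho(m^L*c),\rho(F))=\Hom(c,m*F)=\Hom(m^L*c,F).$$
Both assertions follow.
\end{proof}

\ssec{The imported theorems}

\sssec{}
The first input is the unramified theory, evaluated at the point $S$ of the Ran space.

\begin{thm}[\cite{GLC2,GLC3,GLC5}]\label{t:GLC}
The functor $\BL_G:\bC_G\to\cbC_G$ is an equivalence. It commutes with Hecke functors over the Ran space, and in particular it is linear over the Satake equivalence $\bA\simeq\cbA$.

For each level $Q$ there is an $\bA$-linear equivalence $\Phi_Q:\bH_{G,Q}\to\cbH_{G,Q}$. Let $\BL^0:\bC^0\to\cbC^0$ be the equivalence obtained from $\BL_G$ and the $\Phi_Q$ by Lemma \ref{l:Morita}. For each standard parabolic $P$:
\begin{enumerate}
\item[(a)] $\Phi_P$ takes the $\bA$-linear functor $-\circ\mathsf J_V$ to tensor product with $V$.
\item[(b)] $\BL_M\circ\CT_P\simeq\CTs_P\circ\BL^0$ on $\bC^0_P$.
\item[(c)] $\BL_M(V\star E)\simeq V\otimes\BL_M(E)$. If $\BL_M(E)$ has weight $w$, then the $P$-bundles that lie over the support of $E$ have $\deg(\fn_P)=w+c$, where $c$ is a constant.
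\end{enumerate}
\end{thm}

\sssec{}
Here is the translation from \cite{GLC3}. By \eqref{e:Jacquet}, $\bH_{P,G}$ is the fiber at $S$ of $\on{I}(G,P^-)^{\on{loc}}_{\on{co}}$, and $\bH_{G,P}$ is its dual. The functor $\Phi_P$ is the semi-infinite Satake equivalence \cite[Theorem 2.4.3 and Sect.~5.3]{GLC3}, whose linearity over $\Sph_M$ gives (a). For a general level, $\Phi_Q$ is the tensor product of the one-point equivalences, with the usual Satake equivalence at the points where $Q_x=G$.

The categories $\bC_P^0$ and $\cbC^0_P$ are the ones denoted there by $\Dmod_{\frac12}(\Bun_G)^{-,\on{enh}_{\on{co}}}$ and $\IndCoh_\Nilp(\LS_\cG)^{-,\on{enh}_{\on{co}}}$. The functors $\CT_P$ and $\CTs_P$ restrict on them to the co-enhanced constant terms of \cite[Sects.~8.3, 12.10]{GLC3}. So (b) is \cite[Theorem 15.6.5]{GLC3}, whose hypothesis holds by \cite{GLC5}.

Hecke compatibility is \cite[Corollary 18.3.10]{GLC2}. The second statement in (c) is the matching of components of $\Bun_M$ with characters of $Z(\cM)$; see \cite[Sect.~1.5.3]{GLC1} and \cite[Sect.~15.2]{GLC3}.

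\sssec{}
Regard $\bH$ as a left module over itself. Its spherical part $\bH^0$ is generated by the objects $n\circ m$ with $n\in\bH^c_{Q,G}$ and $m\in\bH^c_{G,Q'}$.

The subcategory $\cbH^0_{Q,Q'}$ consists of the objects supported over $0\in\cg_S$. Indeed, the reduced preimage of $0$ is the smooth stack $\cQ\backslash\cG_S/\cQ'$, which is affine over $\pt/\cQ\times\pt/\cQ'$. So the objects supported on it are generated by the vector bundles $W\boxtimes W'$, and these have the form $n\circ m$.

The second input is the following.

\begin{thm}[{\cite[Theorems 1 and 55]{Bez}, \cite[Theorems A and B]{CD}}]\label{t:Bez}
There is a monoidal equivalence $\bH_{B,B}\simeq\cbH_{B,B}$ that takes $\bH^0_{B,B}$ to $\cbH^0_{B,B}$.
\end{thm}

The subcategory in question corresponds to the lowest two-sided cell. We will not need to compare this equivalence with $\Phi$.

\ssec{Infinitesimal neighborhoods of the zero residue}

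\sssec{}\label{sss:tower}
Let $I\subset\CO(\cn_Q)$ be the ideal of the origin. The sheaves $\kappa_n:=I^n$ and $\delta_n:=\CO/I^n$ are perfect on $\CN_Q$. They give a tower of triangles
$$\kappa_n\to\mathbf 1\to\delta_n$$
in $\cbH^c_{Q,Q}$. The left and right duals of each of these objects agree, and we denote them by $(-)^\vee$. The tower has two properties.
\begin{enumerate}
\item[(T1)] The objects $\delta_n$ and $\delta^\vee_n$ lie in $\cbH^0$. If $F$ lies in the spherical part of a module, then $\colim_n\delta_n^\vee*F\to F$ is an isomorphism.
\item[(T2)] The object $\kappa_n$ is a finite iterated extension of objects $V\otimes\CO[j]$, where $0\le j\le\dim\cn_Q$ and $V$ is an irreducible representation of the Levi of $\cQ$ of weight $\ge n$.
\end{enumerate}
For (T1), note that $\colim\delta_n^\vee$ is the local cohomology of $\CO$ at the origin, and that objects of $\cbH_{Q,G}$ are supported over the origin. For (T2), use the $GL(\cn_Q)$-equivariant minimal free resolution of $I^n$, whose generators have degree $\ge n$ in $\cn_Q^*$.

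\ssec{Recovering the Hecke category}

\sssec{}
For $\bD=\bH$, the functor $\rho$ sends $h$ to the endofunctor $-\circ h$ of $\bN$. It is monoidal if endofunctors are composed in the reverse order.

\begin{prop}\label{p:local}
The functor $\rho$ identifies $\bH^c$ with the category of $\bA$-linear endofunctors of $\bN$ that preserve compactness. The same holds for $\cbH$.
\end{prop}

Applying the equivalences $\Phi_Q$, we get:

\begin{cor}\label{c:local}
There is a monoidal equivalence $\bH\simeq\cbH$ that respects levels, sends $\mathsf J_V$ to $V\otimes\CO_{\CN_P}$, and makes $\BL^0$ linear.
\end{cor}

From now on we use Corollary \ref{c:local} to identify $\bH$ with $\cbH$. In particular, the tower of Sect.~\ref{sss:tower} lives in $\bH$ and satisfies (T1) and (T2) there. The next two subsections prove Proposition \ref{p:local}.

\ssec{Proof on the spectral side}

\sssec{}
Put $Z=Z_{Q,Q'}$. Call $\CF\in\QCoh(Z)$ \emph{$I$-complete} if $\CF\to\lim_n\delta_n\otimes\CF$ is an isomorphism.

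\begin{lem}\label{l:GAGA}
An object $\CF\in\QCoh(Z)$ is coherent if and only if it is $I$-complete and $\delta_1\otimes\CF$ is coherent.
\end{lem}

\begin{proof}
The stack $Z$ is closed in a bundle over $\CN_Q$ with fiber $\mathcal B=\cG_S/\cQ'$. Let $\mathcal T$ be the sum of the powers $0,\dots,\dim\mathcal B$ of an equivariant very ample line bundle on $\mathcal B$. Let $\pi:Z\to\CN_Q$ be the projection.

The functor $\pi_*(\mathcal T\otimes-)$ commutes with limits and is $\QCoh(\CN_Q)$-linear. It is conservative and detects coherence, because the diagonal of $\mathcal B$ lies in the thick subcategory generated by $\mathcal T^\vee\boxtimes\mathcal T$. So we may replace $Z$ by $\CN_Q$.

Let $W,W'$ be complexes of representations of $\cQ$, with $W$ finite-dimensional. The Chevalley complex shows that
\begin{equation}\label{e:weights}
\Hom_{\pt/\cQ}(W,W')=0\quad\text{if all weights of $W'$ exceed all weights of $W$.}
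\end{equation}
For $W'$ finite-dimensional, it follows that $\Hom(W\otimes\CO,W'\otimes I^n)=0$ for $n\gg0$. The objects $W\otimes\CO$ generate, so every coherent object is $I$-complete.

Conversely, let $\CF$ be $I$-complete, with finite-dimensional fiber $\CF_0$ at the origin. We use induction on the number of weights of $\CF_0$. If $\CF_0=0$, then $\CF=0$. Otherwise let $W\to\CF_0$ be the part of lowest weight; it is a subobject because the unipotent radical lowers weights.

By \eqref{e:weights}, $\Hom(W,\CF_0\otimes\Sym^n\cn_Q^*)=0$ for $n\ge1$. So $W\to\CF_0$ lifts to a map $W\otimes\CO\to\CF$. Its cone is $I$-complete and its fiber has fewer weights. Hence the cone is coherent, and so is $\CF$.
\end{proof}

\sssec{}\label{sss:alg}
We now prove two statements.
\begin{enumerate}
\item[(i)] The functor $\Gamma$ is fully faithful on $\cbH^c_{Q,Q'}$.
\item[(ii)] Let $h\in\cbH^0_{Q,Q'}$ be such that $g\circ h$ is compact for every compact $g\in\cbH^0_{Q,Q}$. Then $h$ is the image under $\Gamma$ of a compact object.
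\end{enumerate}
They imply the proposition for $\cbH$ by Lemma \ref{l:Morita}: if $\rho(h)$ preserves compactness, then $h$ satisfies the hypothesis of (ii).

For (i), we have $\Hom(\Gamma h_1,\Gamma h_2)=\lim_n\Hom(h_1,\delta_n\circ h_2)$. For coherent objects this can be computed in $\QCoh(Z)$, where it equals $\Hom(h_1,h_2)$ by Lemma \ref{l:GAGA}.

For (ii), the object $\delta_1\circ h$ is coherent. Each $\delta_n\circ h$ is an iterated extension of its twists by vector bundles, so these objects lie in a fixed range of degrees. Therefore $h':=\lim_n\delta_n\circ h$ is bounded below, and we may treat it as an object of $\QCoh(Z)$.

The object $h'$ is the internal Hom from $\colim\delta_n^\vee$ to $h$. So $h\to h'$ becomes an isomorphism after tensoring with any perfect complex supported at the origin. It follows that $\Gamma h'\simeq h$, that $h'$ is $I$-complete, and that $\delta_1\otimes h'$ is coherent. By Lemma \ref{l:GAGA}, $h'$ is coherent.

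\ssec{Proof on the geometric side}

\sssec{}
For $Q=Q'=B$, statements (i) and (ii) refer only to the monoidal category $\cbH_{B,B}$ and its subcategory $\cbH^0_{B,B}$. By Theorem \ref{t:Bez} they hold for $\bH_{B,B}$. This proves the proposition at Iwahori level.

\sssec{}
Let $\pi_Q\in\bH^c_{B,Q}$ be the kernel of pullback. The unit of $\bH_{Q,Q}$ is a retract of $\pi_Q^R\circ\pi_Q$, by the decomposition theorem for the flag variety of $Q$. For $h\in\bH_{Q,Q'}$ put $h^\sharp:=\pi_Q\circ h\circ\pi_{Q'}^R$. Then $h$ is functorially a retract of $\pi_Q^R\circ h^\sharp\circ\pi_{Q'}$, and
$$\Hom(h_1,\pi_Q^R\circ h_2^\sharp\circ\pi_{Q'})=\Hom(h_1^\sharp,h_2^\sharp).$$
The same formulas hold for endofunctors of $\bN$, compatibly with $\rho$. So full faithfulness follows from the Iwahori case.

If an endofunctor $T$ preserves compactness, then so does $T^\sharp$, and hence $T^\sharp\simeq\rho(g)$ with $g$ compact. Thus $T$ is a retract of $\rho(\pi_Q^R\circ g\circ\pi_{Q'})$. Since $\bH^c$ is idempotent complete, $T$ lies in the image of $\bH^c$.
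\qed

\section{Completeness of Eisenstein series}

In this section we show, on each side separately, that compact Eisenstein series are determined by their maps to spherical objects.

\ssec{Complete objects}

\sssec{}
Let $\bD$ be an $\bH$-module with $\bD_G$ compactly generated. For $F\in\bD^c$ put
$$\wh F:=\Hom(F,-)|_{\bD^0}\in\Funct(\bD^0,\Vect).$$
The functor $F\mapsto\wh F$ is contravariant. It is $\bH^c$-linear, with $h$ acting on the target by precomposition with $h^R$, because it is the Yoneda embedding followed by restriction to a submodule.

We call $F\in\bD^c$ \emph{complete} if $\Hom(F_1,F)\to\Hom(\wh F,\wh F_1)$ is an isomorphism for every $F_1\in\bD^c$.

\begin{lem}\label{l:complete}
\emph{(a)} An object $F\in\bD^c_Q$ is complete if and only if $\lim_n\Hom(F_1,\kappa_n*F)=0$ for all $F_1\in\bD_Q^c$.

\emph{(b)} The complete objects form a thick subcategory, on which $F\mapsto\wh F$ is fully faithful. It is stable under $\bH^c$.
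\end{lem}

\begin{proof}
(a) By (T1), $\wh F=\colim_n\Hom(\delta_n*F,-)$, and $\delta_n*F$ lies in $\bD^0$. By Yoneda's lemma, $\Hom(\wh F,\wh F_1)=\lim_n\Hom(F_1,\delta_n*F)$.

(b) Only the last statement needs proof. Precomposition with $h^R$ is left adjoint to precomposition with $h$. So
$$\Hom(\wh{h*F},\wh F_1)=\Hom(\wh F,\wh{h^L*F_1})=\Hom(h^L*F_1,F)=\Hom(F_1,h*F).\qedhere$$
\end{proof}

\ssec{The spectral side}

\begin{prop}\label{p:spec}
Let $E\in\IndCoh_\Nilp(\LS_\cM)$ be compact, and let $F_1$ be a coherent sheaf on $\LS^P$. For every $i$, the complex $\Hom(F_1,\kappa_n*\Eiss_P(E))$ lies in degrees $>i$ once $n$ is large. In particular, $\Eiss_P(E)$ is complete.
\end{prop}

\sssec{}
We first claim that if $\CG$ is coherent on $\LSP$, then the weights of $\sfq_*\CG$ are bounded below.

Choose a smooth cover $\Spec R\to\LS_\cM$ with a trivialization of the fiber at some $x\in S$. By Lemma \ref{l:geom}(b), the base change of $\LSP$ has the form $\Spec(R')/\check N_P$. Conjugation by $\theta$ extends to an action of the monoid $\mathbb A^1$ on $\cP$ by endomorphisms over $\cM$. Hence the grading of $R'$ by weight is non-negative.

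The sheaf $\CG$ is given by a bounded complex with finitely generated graded cohomology over $H^0(R')$, so its weights are bounded below. Its direct image is computed by the Chevalley complex of $\cn_P$, and $\cn_P^*$ has positive weights. The claim follows.

\sssec{Proof of Proposition \ref{p:spec}}
By (T2), it suffices to show that $\Hom(F_1,\Eiss_P(V\otimes E))$ lies in degrees $>i$ for all irreducible $V$ of large enough weight. Both arguments are coherent, so we can compute in $\QCoh$. The complex equals
$$R\Gamma\bigl(\LS_\cM,V\otimes\sfq_*\CG\bigr),\qquad\CG:=\mathcal Hom(\sfp^*F_1,\sfq^*E).$$
The object $\CG$ is bounded below and has coherent cohomology sheaves. Its truncation $\tau^{>i}\CG$ contributes only in degrees $>i$. The truncation $\tau^{\le i}\CG$ is coherent, so $V\otimes\sfq_*\tau^{\le i}\CG$ has strictly positive weights when the weight of $V$ is large. Its global sections then vanish.

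The last assertion of the proposition follows from Lemma \ref{l:complete}(a).
\qed

\ssec{The geometric side}

\begin{prop}\label{p:geom}
The functor $\CT_P$ has a left adjoint $\Eis_P$. Let $E\in\Dmod(\Bun_M)$ be compact and let $U\subset\Bun^P$ be a quasi-compact open substack. Then $\kappa_n*\Eis_P(E)$ vanishes on $U$ for $n\gg0$, and $\Eis_P(E)$ is complete.
\end{prop}

\sssec{}
Put $\varphi:=\Hom(E,\CT_P(-))$, and let $j$ be the embedding of $U$. We claim that
\begin{equation}\label{e:vanish}
\varphi(\kappa_n^\vee*j_*(-))=0\qquad\text{for }n\gg0.
\end{equation}
By (T2) and Lemma \ref{l:J}, it is enough to show that $\Hom(V\star E,\CT_P(j_*(-)))$ vanishes for irreducible $V$ of large weight.

The object $\BL_M(E)$ has finitely many weights. By Theorem \ref{t:GLC}(c), the $P$-bundles over the support of $V\star E$ have $\deg(\fn_P)$ at least the weight of $V$ minus a constant. But $\fn_P$ gives a subbundle of the adjoint bundle, and the degrees of such subbundles are bounded above on $U$. So for $V$ of large weight these $P$-bundles avoid $U$, and base change gives the claim.

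\sssec{}
Next, $\varphi(h*-)$ is corepresentable for every compact $h\in\bH^0_{P,P}$. We may assume that $h=n\circ m$, with $n\in\bH^c_{P,G}$ and $m\in\bH^c_{G,P}$. By Theorem \ref{t:GLC}(b) and Corollary \ref{c:local}, the functor $\varphi(n*-)$ on $\bC_G$ is corepresented by $\BL_G^{-1}(n^L*\Eiss_P(\BL_ME))$. The functor $m*-$ has a left adjoint, so the assertion follows.

By \eqref{e:vanish}, $\varphi\circ j_*\simeq\varphi(\delta_n^\vee*j_*(-))$ for large $n$. Hence $\varphi\circ j_*$ is corepresented by some $F_U\in\Dmod(U)$. Let $U$ run through an increasing sequence that exhausts $\Bun^P$. By Yoneda's lemma the $F_U$ are compatible with restriction, so they glue to an object $F$, and
$$\Hom(F,F')=\lim_U\varphi(j_*j^*F').$$

A compact D-module is $!$-extended from a quasi-compact open substack \cite[Proposition 2.3.7]{DG}. Apply this to $E$. Since $\sfq$ is quasi-compact, $\varphi(F')\to\varphi(j_*j^*F')$ is an isomorphism for large $U$. So $F$ corepresents $\varphi$. As the compact $E$ generate, $\Eis_P$ exists, and it preserves compactness.

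\sssec{}
By adjunction, \eqref{e:vanish} now says that $j^*(\kappa_n*\Eis_P(E))=0$ for $n\gg0$. Any compact $F_1$ is $!$-extended from some $U$, so $\Hom(F_1,\kappa_n*\Eis_P(E))=0$ for $n\gg0$. We conclude by Lemma \ref{l:complete}(a).
\qed

\section{The category generated by spectral Eisenstein series}\label{s:gen}

\ssec{Statement}

\sssec{}
Let $\cbC_\Pi\subset\cbC$ be the $\bH$-submodule generated by the images of $\Eiss_P$ for $P\in\Pi$. Define $\bC_\Pi\subset\bC$ in the same way; its component at level $Q$ is $\Dmod(\Bun^Q)_\Pi$.

\begin{prop}\label{p:gen}
The component of $\cbC_\Pi$ at level $Q$ consists of all objects of $\IndCoh_\Nilp(\LS^Q)$ that are set-theoretically supported on $\LS^Q_\Pi$.
\end{prop}

\ssec{Choosing a reduction}

\begin{lem}\label{l:reduction}
Let $\sigma$ be a $k$-point of $\LS^Q_\Pi$, and let $a\in\Gamma_\nabla(\cg_\sigma)$ be nilpotent. Then $\sigma$ has a horizontal $\cP$-reduction, with $P\in\Pi$, for which $a$ and all residues lie in $\cn_P$.
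\end{lem}

\begin{proof}
Fix $y\in X-S$, and let $D\subset\cG$ be the differential Galois group of $\sigma|_{X-S}$ at $y$. Horizontal parabolic reductions of $\sigma$ correspond to parabolic subgroups containing $D$. Put $D':=D\cdot\exp(k\,a(y))$; the second factor is central in $D'$.

Let $\cP$ be minimal among the parabolics containing $D'$. The image of $D'$ in $\cM$ lies in no proper parabolic, so it is reductive by the Borel--Tits theorem. Hence $a(y)\in\cn_P$, and by horizontality $a$ lies in $\cn_P$ everywhere.

It follows that $D$ and $D'$ have the same image in $\cM$. So $\cP$ is also minimal among the parabolics containing $D$. The Levi subgroups of all such minimal parabolics are conjugate: each is conjugate to the centralizer of a maximal torus of $Z_\cG(D_0)$, where $D_0$ is a Levi factor of $D$. By assumption $D$ lies in a parabolic of type in $\Pi$. As $\Pi$ is saturated, $P\in\Pi$.

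Let $V$ be a representation of $\cM$. The connection $V_\sigma|_{X-S}$ is semisimple, and its simple summands are subquotients of connections $W_\sigma|_{X-S}$ for representations $W$ of $\cG$. Since $\sigma\in\LS^Q_\Pi$, each $W_\sigma$ is filtered by connections without poles. So $V_\sigma|_{X-S}$ extends to $X$ without poles. An extension with nilpotent residues is unique, so $V_\sigma$ has no poles. Thus the residues of $\sigma$ lie in $\cn_P$.
\end{proof}

\ssec{Proof of Proposition \ref{p:gen}}

\sssec{}
For $P\in\Pi$ put $\CX_P:=Z_{Q,P}\times_{\CN_P}\LSP$, and consider
$$\LS^Q\overset{f}\longleftarrow\CX_P\overset{r}\longrightarrow Z_{Q,P}\times\LS_\cM.$$
By Lemma \ref{l:geom}(a), $f$ is schematic and proper. The union of the images of these maps is $\LS^Q_\Pi$, which is therefore closed. The map $r$ is a base change of $\LSP\to\CN_P\times\LS_\cM$. So it is quasi-smooth, and it is affine by Lemma \ref{l:geom}(b).

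By base change, $h*\Eiss_P(E)\simeq f_*r^*(h'\boxtimes E)$, where $h'$ is the twist of $h$ by a fixed shifted line bundle. In particular, objects of $\cbC_\Pi$ are supported on $\LS^Q_\Pi$.

\sssec{}
For the converse, let $\Lambda\subset\Sing(\CX_P)$ be the image of $\Sing(Z_{Q,P})\times\{0\}$. By (S2), the objects $r^*(h'\boxtimes E)$ with $E\in\IndCoh_{\{0\}}(\LS_\cM)$ generate $\IndCoh_\Lambda(\CX_P)$.

The cotangent sequence of $\CX_P\to Z_{Q,P}$ and Sect.~\ref{sss:sing} show that $\Lambda$ is the kernel of $\Sing(\CX_P)\to\Gamma_\nabla(\cg_\sigma/\cn_{P,\sigma})$. Hence $\Sing(f)(a)\in\Lambda$ if and only if $a\in\cn_P$.

By Lemma \ref{l:reduction}, the projections of the sets $\Sing(f)^{-1}(\Lambda)$, for $P\in\Pi$, cover exactly the part of $\Nilp$ that lies over $\LS^Q_\Pi$. Now apply (S3) to $\bigsqcup_{P\in\Pi}\CX_P\to\LS^Q$.
\qed

\section{The equivalence on Eisenstein parts}

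We now put the two sides together.

\ssec{Statement of the result}

\sssec{}
Together with Proposition \ref{p:gen}, the next theorem gives Theorem \ref{t:intro}.

\begin{mainthm}\label{t:main}
For every saturated $\Pi$ there is an $\bH$-linear equivalence $\BL:\bC_\Pi\to\cbC_\Pi$. These equivalences are compatible with enlarging $\Pi$, and they have the following properties.
\begin{enumerate}
\item[(a)] If $G\in\Pi$, then $\BL$ extends $\BL^0$, and in particular $\BL_G$.
\item[(b)] $\BL\circ\Eis_P\simeq\Eiss_P\circ\BL_M$ for $P\in\Pi$. For every $P$, we have $\BL_M\circ\CT_P\simeq\CTs_P\circ\BL$ on the level $P$ component of $\bC_\Pi$.
\item[(c)] For every $m$, the Hecke functors of representations $V$ of $\cG^m$ preserve $\bC_\Pi\otimes\Dmod((X-S)^m)$. The functor $\BL\otimes\on{Id}$ takes them to tensor product with the tautological local systems $V_\sigma$, monoidally in $V$.
\end{enumerate}
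\end{mainthm}

\ssec{Proof of Theorem \ref{t:main}}

\sssec{}
The category $\bC_\Pi$ is the ind-completion of the thick subcategory $\bC_\Pi^c\subset\bC^c$ generated by the objects $h*\Eis_P(E)$, with $P\in\Pi$ and with $h$ and $E$ compact. The same holds for $\cbC_\Pi$.

By Propositions \ref{p:spec} and \ref{p:geom} and Lemma \ref{l:complete}(b), all objects of $\bC_\Pi^c$ and $\cbC_\Pi^c$ are complete. Using $\BL^0$ and Corollary \ref{c:local}, we obtain two fully faithful $\bH^c$-linear functors
$$\bC_\Pi^c\hookrightarrow\Funct(\bC^0,\Vect)^{\on{op}}\simeq\Funct(\cbC^0,\Vect)^{\on{op}}\hookleftarrow\cbC^c_\Pi.$$

\sssec{}
For compact $E$ and for $F\in\bC_P^0$, Theorem \ref{t:GLC}(b) gives
$$\Hom(\Eis_P(E),F)\simeq\Hom(\BL_ME,\CTs_P(\BL^0F))\simeq\Hom(\Eiss_P(\BL_ME),\BL^0F),$$
functorially in $E$ and $F$. So the two embeddings match $\Eis_P(E)$ with $\Eiss_P(\BL_ME)$. By linearity they have the same essential image. Ind-extending the resulting equivalence $\bC_\Pi^c\simeq\cbC_\Pi^c$ gives $\BL$.

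By construction, $\BL$ is $\bH$-linear, compatible with enlarging $\Pi$, and compatible with Eisenstein series. On compact objects of $\bC^0$ the functor $F\mapsto\wh F$ is the Yoneda embedding, which gives (a). For the statement about constant terms, enlarge $\Pi$ to contain all parabolics and pass to right adjoints.

\sssec{}
For (c), tensor both modules with $\Dmod((X-S)^m)$. We check that $\Eis_P(E)\boxtimes\CM$ and $\Eiss_P(\BL_ME)\boxtimes\CM$ are complete for compact $E$ and $\CM$. On the geometric side, the vanishing on quasi-compact opens in Proposition \ref{p:geom} applies unchanged. On the spectral side, the complexes in Proposition \ref{p:spec} get tensored with a bounded complex $\Hom(\CM_1,\CM)$, so their limit is still zero. Thus $\BL\otimes\on{Id}$ is the equivalence produced by the above construction.

Let $V$ be finite-dimensional. Its Hecke functor $H_V$ commutes with $\bH$, and $H_{V^*}$ is its adjoint on both sides. By the proof of Lemma \ref{l:complete}(b), $H_V$ preserves completeness, and it commutes with $F\mapsto\wh F$. The functor $\BL^0\otimes\on{Id}$ takes $H_V$ to $V_\sigma\otimes-$, because $\BL_G\otimes\on{Id}$ does. By Proposition \ref{p:gen}, $V_\sigma\otimes-$ preserves $\cbC_\Pi\otimes\Dmod((X-S)^m)$.

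Let $F$ be a compact object of $\bC_\Pi\otimes\Dmod((X-S)^m)$. Then
$$H_V(F)\quad\text{and}\quad(\BL\otimes\on{Id})^{-1}\bigl(V_\sigma\otimes(\BL\otimes\on{Id})(F)\bigr)$$
are complete objects whose images under $F\mapsto\wh F$ are canonically identified. By full faithfulness they are isomorphic, functorially in $F$ and monoidally in $V$.
\qed

\ssec{A case of the full conjecture}

\begin{cor}\label{c:elliptic}
Let $X$ have genus one, $S=\{x\}$ and $G=GL_2$. Then
$$\Dmod(\Bun^B)\simeq\IndCoh_\Nilp(\LS^B).$$
\end{cor}

\sssec{}
Take $\Pi=\{B,G\}$. Two invertible complex $2\times2$ matrices whose commutator has trace $2$ have a common eigenvector. By Riemann--Hilbert and the Lefschetz principle, $\LS^B_\Pi$ is therefore all of $\LS^B$.

It remains to show that an object $F\in\Dmod(\Bun^B)$ that is right orthogonal to $\bC_\Pi$ vanishes. Such an $F$ is killed by $\CT_B$ and by direct image to $\Bun_G$, and the same is true of all its Hecke translates. After extending scalars, it suffices to show that the $!$-fiber of $F$ is zero at every $k$-point $(\mathcal E,\ell)$, where $\ell\subset\mathcal E_x$ is a line.

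\sssec{}
We use two observations.
\begin{enumerate}
\item[(i)] Suppose that $F$ vanishes on $\mathbb P(\mathcal E_x)$ outside one orbit of $\on{Aut}(\mathcal E)$. Then it vanishes on that orbit too. Indeed, its de Rham cohomology on $\mathbb P(\mathcal E_x)$ is zero. The stabilizers are connected, so on the orbit $F$ lies in the subcategory generated by the constant sheaf, where cohomology is conservative.
\item[(ii)] If $\mathcal E=L\oplus L'$ and $\on{Ext}^1(L',L)=0$, then $F$ vanishes at $\ell=L_x$. Indeed, the fiber of $\Bun_B$ over $(L,L')$ is the classifying stack of a vector group, and $\CT_B(F)=0$.
\end{enumerate}

\sssec{}
Let $\mathcal E$ be semistable of even degree. If $\mathcal E=L\oplus L$, there is one orbit and (i) applies. If $\mathcal E=L\oplus L'$ with $L\not\simeq L'$, apply (ii) to $L$ and to $L'$, and then (i).

Otherwise $\mathcal E$ is the non-split self-extension of some $L$. The fiber of $\Bun_B$ over $(L,L)$ is $\mathbb A^1\times\pt/\mathbb G_a$. The object $F$ vanishes at the origin and is constant on the complement, so $\CT_B(F)=0$ forces $F$ to vanish at $(\mathcal E,L_x)$. Now apply (i).

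\sssec{}
Let $\mathcal E=L\oplus L'$ with $\deg L>\deg L'$. By (ii), $F$ vanishes at $\ell=L_x$. If $\deg L-\deg L'\ge2$, the other lines form one orbit and (i) applies.

Two cases remain: $\deg L-\deg L'=1$ with $\ell\ne L_x$, and $\mathcal E$ stable of odd degree. In both, the bundle $\ker(\mathcal E\to\mathcal E_x/\ell)$ is semistable of even degree. This modification defines an automorphism of $\Bun^B$ that acts as a Hecke functor. Applying the previous paragraph to the corresponding translate of $F$ finishes the proof.
\qed

\end{document}
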